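\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\op}{\operatorname{op}_h}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Obs}{\mathcal{G}_T}
\begin{document}

\title{Semiclassical measures and Schr\"odinger observability\\ are not determined by the geodesic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the observability of the Schr\"odinger equation on a closed Riemannian manifold, and hence its exact controllability, cannot be characterized in terms of the geodesic flow. First, we consider an explicit family of analytic metrics $g_c$ on the three-torus that all have the same geodesic flow on the tangent bundle. Every compact subset of $(1/8,\infty)$ is, for a suitable observation weight, exactly the set of $c$ for which observability fails. Second, on every closed three-manifold we construct a metric and two weights whose sets of unobserved geodesics are exchanged by a homogeneous symplectic symmetry of the flow, defined near those sets. One weight observes in arbitrarily short time and the other in no time. The set of time-dependent semiclassical measures is not determined by the flow either, and observability is inherited neither by products with a circle nor by finite coverings. The proofs rest on a necessary and sufficient condition for observability on a class of integrable metrics, which involves the Bohr--Sommerfeld lattice.\medskip

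\noindent\textbf{Mathematics Subject Classification:} Primary 81Q20; Secondary 35Q41, 37J35, 58J47, 93B07.
\end{abstract}

\section{Introduction}

The correspondence principle leads one to expect that, on a closed Riemannian manifold $(M,g)$, the high-frequency behavior of solutions to
\begin{equation}
i\partial_t u+\Delta u=0,\qquad (t,x)\in\R\times M, \label{SE}
\end{equation}
can be read off from the geodesic flow. There are two standard ways of testing this expectation.

The first, introduced by Maci\`a \cite{M09}, is to describe the \emph{time-dependent semiclassical measures}. Given data $(u_h)$ oscillating at frequency $1/h$, these are the measures $\mu(t)$ on $T^*M$ defined, along a subsequence, by
\begin{equation}
\lim_{h\to0^+}\int_\R\varphi(t)\,(\op(\sigma)e^{it\Delta}u_h|e^{it\Delta}u_h)\,dt=\int_\R\varphi(t)\int_{T^*M}\sigma\,d\mu(t)\,dt \label{conv}
\end{equation}
for $\varphi\in L^1(\R)$ and $\sigma\in C_c^\infty(T^*M)$.

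The second is to decide which regions every solution must visit. Let $a\in C^\infty(M)$ be a \emph{weight}, that is, a non-negative function that is not identically zero. We say that $a$ \emph{observes in time} $T$ if
\begin{equation}
\|u\|^2\leq C\,\Obs(u)\quad\text{for all }u\in L^2(M),\qquad \Obs(u):=\int_0^T(a\,e^{it\Delta}u|e^{it\Delta}u)\,dt. \label{obs}
\end{equation}
An open set $\omega$ is said to observe if this holds with $a=\mathbf{1}_\omega$. By duality, (\ref{obs}) is equivalent to the exact controllability of (\ref{SE}) in $L^2(M)$ by source terms $a^{1/2}f$.

Both questions are delicate, because one unit of time corresponds to a geodesic length of order $1/h$, far beyond the range of Egorov's theorem. The known answers are of two kinds.\medskip

\noindent\textbf{Geometric control.} Lebeau \cite{Le} proved that (\ref{obs}) holds if every geodesic meets $\{a>0\}$. For the wave equation this condition is necessary and sufficient for observability in some time \cite{BLR,BG}. For (\ref{SE}) it is necessary on Zoll manifolds, as a consequence of the averaging formula of \cite{M09} (see \cite{M11}).\medskip

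\noindent\textbf{Dispersion.} In other geometries solutions cannot stay near the unobserved geodesics. Every non-empty open set observes on flat tori \cite{Ha,Ja,M10,AM} and on surfaces with Anosov geodesic flow \cite{DJN}. Sufficiently thin hyperbolic sets of geodesics may be left unobserved \cite{BZ,AR}, and on the disk it is enough to observe near a piece of the boundary \cite{ALM}. For integrable systems, Anantharaman, Fermanian-Kammerer and Maci\`a \cite{AFM} obtain dispersion and observability from a non-degeneracy condition on the Hessian of the Hamiltonian in action variables (see also \cite{Wu}).\medskip

\noindent\textbf{The general problem.} In all these results the hypothesis concerns the classical motion. Finding a necessary and sufficient condition on a general manifold is a well-known open problem; see the survey \cite{La}. We prove that no such condition can be expressed through the geodesic flow, in either of two natural senses.

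Theorem \ref{ThmSame} exhibits metrics with identical geodesic flows on $TM$, among which observability fails for a prescribed compact set of parameters. These metrics induce different symplectic forms on $TM$, so one might still hope for a criterion in terms of the Hamiltonian system near the unobserved geodesics. Theorem \ref{ThmConj} excludes that as well. Both results come from an analysis of resonant tori that yields the exact criterion of Theorem \ref{ThmCrit}.

Several ingredients have precedents. The effective evolution on a resonant torus, generated by the Hessian and depending on a Floquet parameter, was identified in \cite{AFM}. That paper also gives Fourier multipliers with indefinite Hessian whose semiclassical measures are singular. Transport at finite speed caused by a zero-point energy appears in the work of Burq and Sun on the Grushin operator \cite{BS}. The earlier result closest to ours in spirit is due to Maci\`a and Rivi\`ere \cite{MR}, who showed that Zoll metrics with conjugate geodesic flows can have different eigenfunction limits. That difference only develops when $t$ is of order $1/h$, and it affects neither (\ref{conv}) nor (\ref{obs}).

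Our results have limits. The examples require dimension at least three, the conjugacy in Theorem \ref{ThmConj} is not global, and the criterion applies only to a class of symmetric metrics and weights. We do not characterize observability on an arbitrary manifold.

Section \ref{SecR} contains the statements and Section \ref{SecB} the background. The criterion is proved in Section \ref{SecP} and applied in Sections \ref{SecS} and \ref{SecC}. Section \ref{SecO} transfers the examples to other manifolds.\medskip

\noindent\textbf{Notation and conventions.} Manifolds are closed and connected. We write $\T=\R/2\pi\Z$ and $D=-i\partial$. Integrals in angle variables are taken for the normalized Haar measure. The norm and scalar product of $L^2(M)$ are $\|\cdot\|$ and $(\cdot|\cdot)$, and $\op$ is a semiclassical quantization, for which we refer to \cite{DS,Zw}. The parameter $h$ ranges over a sequence tending to zero.

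We set $p(x,\xi)=\|\xi\|_x^2$ and parametrize geodesics in $T^*M$ by the Hamiltonian flow of $p$. The \emph{unobserved set} $K_a\subset S^*M$ consists of the points whose entire geodesic lies in $\{a=0\}$. The cone it generates in $T^*M\setminus0$ is $\R_+K_a$.

\section{Statement of the results}\label{SecR}

On $\T^3$, with coordinates $(r,y_1,y_2)$, consider the analytic metrics
\begin{equation}
g_c=dr^2+\frac{dy_1^2}{2-\cos r}+\frac{dy_2^2}{c},\qquad c>0. \label{gc}
\end{equation}
Each is the product of a fixed surface with a circle, so the Levi-Civita connection does not depend on $c$. All the $g_c$ therefore have the same geodesic flow on $T\T^3$, the same Jacobi fields and the same conjugate points.

\begin{theorem}\label{ThmSame}
For every non-empty compact set $F\subset(1/8,\infty)$ there is a weight $a$ on $\T^3$ with the following properties.

i) If $c\notin F$, then $a$ observes for $g_c$ in every time $T>0$. So does the open set $\{a>0\}$.

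ii) If $c\in F$, then $a$ observes for $g_c$ in no time. There is a semiclassical measure of total mass one, independent of $t$, that is carried by $K_a$.

iii) If $c$ is an interior point of $F$, then the open set $\{a>0\}$ observes in no time.

iv) Outside a countable set of values of $c$, the eigenspaces of the Laplacian do not depend on $c$, and all eigenfunctions satisfy $\|\psi\|^2\leq C(a\psi|\psi)$.
\end{theorem}

Thus, with the geodesic flow and the weight held fixed, observability can fail exactly on a Cantor set of metrics. Taking for $F$ an interval, we see from iv) that even the flow and the eigenfunctions together do not decide the question.

In the next result the symplectic structure is preserved too.

\begin{theorem}\label{ThmConj}
Every three-dimensional manifold $M$ carries a smooth metric and two weights $a_1,a_2$ such that:

i) there are an invariant conic neighborhood $\mathcal U$ of $K_{a_1}\cup K_{a_2}$ in $T^*M\setminus0$ and a homogeneous symplectic involution $\Phi$ of $\mathcal U$ with $p\circ\Phi=p$ and $\Phi(K_{a_1})=K_{a_2}$;

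ii) $a_1$ observes in no time, whereas $a_2$ observes in every time $T>0$.
\end{theorem}

The map $\Phi$ commutes with the geodesic flow. The proof gives a stationary semiclassical measure on $K_{a_1}$, and by ii) its image under $\Phi$ is not a semiclassical measure. There is also a formulation for open sets. No open set whose closure misses $\{a_1=0\}$ ever observes, while for each $T$ the set $\{a_2>\varepsilon\}$ observes once $\varepsilon$ is small.

Two natural stability properties fail for the same reasons.

\begin{corollary}\label{Cor}
i) There are an analytic surface $N$, an open set $\omega\subset N$ met by every geodesic, a circle $S$ and an open arc $J\subset S$ such that $\omega\times J$ observes on $N\times S$ in no time.

ii) There are a metric and a weight on $\T^3$ such that the weight observes in every time, but its lift to a double cover observes in no time.
\end{corollary}

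We now describe the mechanism. Call a metric on $\T_r\times\T_y^2$ \emph{invariant} if, in the dual variables $(\rho,\eta)$,
\[
p=\rho^2+V(r,\eta),
\]
where $V(r,\cdot)$ is a smooth family of positive definite quadratic forms. A pair $(E,\eta)$ is a \emph{well} if $\{r:V(r,\eta)\leq E\}$ is a proper arc $[r_-,r_+]$, with $V<E$ inside and $\partial_rV\neq0$ at both ends. Its actions are
\[
I=(I_0,I_1,I_2),\qquad I_0=\frac1\pi\int_{r_-}^{r_+}\sqrt{E-V(r,\eta)}\,dr,\qquad (I_1,I_2)=\eta .
\]
They fill an open cone $\mathcal C\subset\R^3$, on which $E=G(I)$ with $G$ smooth, homogeneous of degree two, and $\partial_{I_0}G>0$.

The level set of $(p,\eta)$ at a well is a Lagrangian torus $\mathcal L_I$. We use the angles $\theta\in\T^3$ conjugate to $I$ that vanish at $r=r_-$, $y=0$. They are homogeneous of degree zero, the flow is $\dot\theta=\nabla G(I)$, and translations of $y$ act by the same translations of $(\theta_1,\theta_2)$. The \emph{Bohr--Sommerfeld lattice} is
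\[
\Lambda=\left(\Z+\tfrac12\right)\times\Z^2 .
\]

Let $k\in\Z^3$ be primitive with $k\cdot\nabla G(I)=0$. Then $\mathcal L_I$ is foliated by the invariant two-tori $\mathcal T(I,k,s)=\{k\cdot\theta=s\}$, $s\in\T$. We attach two numbers to this resonance:
\begin{equation}
\gamma=\tfrac12\,k\cdot G''(I)k,\qquad
\delta=\inf\Big\{\liminf_{h\to0^+}|k\cdot\nabla G(\nu_h)|\ :\ \nu_h\in\Lambda,\ h\nu_h\to I\Big\}\in[0,\infty]. \label{gd}
\end{equation}
The first measures dispersion across the two-tori. The second is the smallest speed of transport across them that quantization permits. Neither changes when $I$ is dilated.

Call a weight \emph{symmetric} if it is invariant under $y\mapsto y+sv$, $s\in\R$, for some $v\in\Z^2\setminus\{0\}$. Its restriction $a_I(\theta)$ to $\mathcal L_I$ then has Fourier modes in
\[
L=\{l\in\Z^3:(l_1,l_2)\cdot v=0\}.
\]
Since $\partial_{I_0}G>0$, the lattice $\{l\in L:l\cdot\nabla G(I)=0\}$ has rank at most one. If the rank is zero, the average of $a_I$ along every orbit equals its mean over $\mathcal L_I$. Hence, if $\mathcal L_I$ contains an unobserved geodesic and $a_I\not\equiv0$, this lattice has a generator $k$, and the average along the orbit of $\theta$ is $b(k\cdot\theta)$, where
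\[
b(s)=\sum_{n\in\Z}\widehat{a_I}(nk)e^{ins}
\]
is the mean of $a$ over $\mathcal T(I,k,s)$. In this case we let $w\geq0$ be the greatest length of a closed arc on which $b$ vanishes.

\begin{theorem}\label{ThmCrit}
Let $a$ be a symmetric weight for an invariant metric on $\T^3$, and suppose that $K_a$ is contained in the union of the tori $\mathcal L_I$, $I\in\mathcal C$. Then $a$ observes in time $T$ if and only if every $\mathcal L_I$ that meets $K_a$ satisfies
\begin{equation}
a_I\not\equiv0,\quad\text{and}\quad \big(\gamma\neq0\ \text{ or }\ T\delta>w\big). \label{crit}
\end{equation}
\end{theorem}

In Theorem \ref{ThmSame} the flow fails to determine $\gamma$. In Theorem \ref{ThmConj} the Hamiltonian system fails to determine $\delta$, because $\Phi$ does not respect the half-integer Maslov shift in $\Lambda$.

\section{Semiclassical measures and the joint spectrum}\label{SecB}

A sequence $(u_h)$ is \emph{normalized} if $\|u_h\|=1$ and the spectral support of $u_h$ for $-h^2\Delta$ lies in a fixed compact subset of $(0,\infty)$. We use the following known facts. In (C) and (D) the metric is invariant.

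\begin{itemize}
\item[(A)] \emph{Limits} \cite[Theorems 1 and 2]{M09}. A normalized sequence has a subsequence for which (\ref{conv}) holds, also when $\op(\sigma)$ is replaced by multiplication by a continuous function on $M$. For almost every $t$, $\mu(t)$ is an invariant probability measure on $T^*M\setminus0$. In particular, if $\Obs(u_h)\to0$, then $\mu(t)$ is carried by $\R_+K_a$ for almost every $t\in(0,T)$.

\item[(B)] \emph{The circle} \cite{Ha,La}. On $\T$, every non-empty open arc observes in every positive time.

\item[(C)] \emph{Functional calculus} \cite{Ch}, \cite[Chapter 8]{DS}. For $f\in C_c^\infty(\R^3)$, the operator $f_h:=f(-h^2\Delta,hD_y)$ is a semiclassical pseudodifferential operator with principal symbol $f(p,\eta)$, microlocalized on the support of that symbol. As $f_h$ commutes with $e^{it\Delta}$, we have, for almost every $t$,
\begin{equation}
\|f_hu_h\|^2\longrightarrow\int|f(p,\eta)|^2\,d\mu(t). \label{mass}
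\end{equation}

\item[(D)] \emph{Bohr--Sommerfeld rules} \cite{HR,CdV}. Consider the joint eigenvalues $(\lambda,m)$ of $(-\Delta,D_y)$ for which $(h^2\lambda,hm)$ lies in a small neighborhood of a given well. For small $h$ they are simple, and they are exactly the points of that region of the form $(\lambda_\nu,\nu_1,\nu_2)$, $\nu\in\Lambda$, where
\[
\lambda_\nu=G(\nu)+G_0(\nu)+\mathcal O(|\nu|^{-1})
\]
and $G_0$ is smooth and homogeneous of degree zero. We write $\psi_\nu$ for corresponding unit eigenfunctions.
\end{itemize}

To obtain (D) from the cited one-dimensional result, conjugate by the square root of the Riemannian density. This turns $-\Delta$ into $D_r^2+V(r,D_y)+V_0(r)$ with $V_0$ smooth. On the mode $e^{im\cdot y}$, with $\hbar=1/|m|$, this is $\hbar^{-2}$ times the single-well operator $\hbar^2D_r^2+V(r,m/|m|)+\hbar^2V_0$. One applies the rules modulo $\mathcal O(\hbar^3)$, with $m/|m|$ as a smooth parameter.

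By (D) and Taylor's formula, if $h\nu\to I\in\mathcal C$ and $l\in\Z^3$ is fixed, then
\begin{equation}
\lambda_{\nu+l}-\lambda_\nu=l\cdot\nabla G(\nu)+\tfrac12\,l\cdot G''(I)l+o(1). \label{taylor}
\end{equation}

The following reduction to high frequencies goes back to \cite{Le}.

\begin{lemma}\label{LemHF}
On any manifold, a weight observes in time $T$ if and only if no normalized sequence satisfies $\Obs(u_h)\to0$.
\end{lemma}

\begin{proof}
Necessity is clear. For sufficiency, take a real $\varphi\in C_c^\infty((0,\infty))$ with $\sum_{j\geq0}\varphi(4^{-j}x)^2=1$ for $x\geq1$, and set $\varphi_j=\varphi(-4^{-j}\Delta)$. The hypothesis gives $C$ and $j_0$ such that $\|\varphi_ju\|^2\leq C\Obs(\varphi_ju)$ for all $u$ and $j\geq j_0$. Since $\|[\varphi_j,a]\|=\mathcal O(2^{-j})$ and $\varphi_j$ has finite rank, $\sum_{j\geq j_0}\varphi_ja\varphi_j-a$ is compact. Summing in $j$, we find that the non-negative operator defined by $\Obs$ has its essential spectrum in $[1/C,\infty)$.

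It remains to show that this operator is injective. Suppose $\Obs(u)=0$. The function $t\mapsto ae^{it\Delta}u$ is holomorphic in the lower half-plane, continuous up to the real axis, and zero on $[0,T]$. So it vanishes identically. Every eigenfunction component of $u$ then vanishes on $\{a>0\}$, and $u=0$ by elliptic unique continuation.
\end{proof}

Near a regular torus, joint eigenfunctions behave like exponentials in the angles.

\begin{lemma}\label{LemFrame}
Let $\nu_h\in\Lambda$ satisfy $h\nu_h\to I\in\mathcal C$. For $l\in\Z^3$ there are unit multiples $\phi_l=\phi_{l,h}$ of $\psi_{\nu_h+l}$ such that
\[
(\op(\sigma)\phi_l|\phi_{l'})\longrightarrow\int_{\T^3}\sigma(I,\theta)e^{i(l-l')\cdot\theta}\,d\theta
\]
for all $l,l'$ and all $\sigma$ in $C_c^\infty(T^*M)$ or in $C^\infty(M)$.
\end{lemma}

\begin{proof}
Write $\nu=\nu_h$. Any semiclassical measure of $(\psi_\nu)$ is a probability measure on $\mathcal L_I$ invariant under the flows of $p,\eta_1,\eta_2$. These flows generate all translations of the torus, so the measure is $d\theta$.

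Let $\chi\in C_c^\infty(\mathcal C)$ equal one near $I$, and put $S_l=\op(\chi e^{il\cdot\theta})$. Then $\|S_l\psi_\nu\|\to1$. If $Q$ is $-h^2\Delta$ or $hD_{y_j}$, its principal symbol $q$ is a function of the actions, and
\[
[Q,S_l]=h\op\big((l\cdot\nabla q)\chi e^{il\cdot\theta}\big)+\mathcal O(h^2).
\]
Since $\psi_\nu$ concentrates on $\mathcal L_I$, it follows that $[Q,S_l]\psi_\nu=h\,l\cdot\nabla q(I)\,S_l\psi_\nu+o(h)$. With (\ref{taylor}) this gives
\[
(D_{y_j}-\nu_j-l_j)S_l\psi_\nu=o(1),\qquad(-\Delta-\lambda_{\nu+l})S_l\psi_\nu=o(1/h).
\]
By (D), every other joint eigenvalue differs from that of $\psi_{\nu+l}$ either by at least one in $m$, or by at least a constant times $1/h$ in $\lambda$. Hence $S_l\psi_\nu=\phi_l+o(1)$ for a unit multiple $\phi_l$ of $\psi_{\nu+l}$. The claim follows because $S_{l'}^*\op(\sigma)S_l$ has principal symbol $\chi^2\sigma e^{i(l-l')\cdot\theta}$.
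\end{proof}

\section{Proof of Theorem \ref{ThmCrit}}\label{SecP}

We treat each torus separately. The first proposition constructs solutions that do not disperse.

\begin{proposition}\label{PropConc}
Let $I\in\mathcal C$ and let $k$ be primitive, with $k\cdot\nabla G(I)=0$, $\gamma=0$ and $\delta<\infty$. There is $\beta\in\{\delta,-\delta\}$ with the following property. For every $s\in\T$, some normalized sequence has as $\mu(t)$ the Haar measure of $\mathcal T(I,k,s+\beta t)$.
\end{proposition}

\begin{proof}
A diagonal argument gives $\nu_h\in\Lambda$ with $h\nu_h\to I$ and $k\cdot\nabla G(\nu_h)\to\beta$, where $|\beta|=\delta$. By (\ref{taylor}), $\lambda_{\nu_h+nk}-\lambda_{\nu_h}\to n\beta$ for each $n\in\Z$.

Let $P(x)=\sum c_ne^{inx}$ be a trigonometric polynomial of $L^2$ norm one, and put $u_h=\sum c_n\phi_{nk}$. Locally uniformly in $t$,
\[
e^{it\Delta}u_h=e^{-it\lambda_{\nu_h}}\sum c_ne^{-in\beta t}\phi_{nk}+o(1).
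\]
By Lemma \ref{LemFrame}, the measure of this sequence is $|P(k\cdot\theta-\beta t)|^2d\theta$ on $\mathcal L_I$. Now let $|P|^2$ run through the Fej\'er kernels centered at $s$, and extract a diagonal sequence.
\end{proof}

The second proposition shows that there is no other obstruction.

\begin{proposition}\label{PropDisp}
Let $a$ be symmetric, and let $\mathcal L_I$ meet $\R_+K_a$ and satisfy (\ref{crit}). Let $(u_h)$ be a normalized sequence with measure $\mu$ such that $\Obs(u_h)\to0$. Then some neighborhood of $\mathcal L_I$ is null for $\mu(t)$, for almost every $t$.
\end{proposition}

\begin{proof}
\emph{Step 1: an estimate on the circle.} If $\gamma\neq0$, call every $\beta\in\R$ admissible. If $\gamma=0$, fix $\delta_0$ with $w/T<\delta_0<\delta$, and call $\beta$ admissible when $|\beta|\geq\delta_0$. We claim that there is $c_0>0$ such that, for all admissible $\beta$ and all finitely supported $(c_n)$,
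\begin{equation}
\int_0^T\!\!\int_\T b(s)\Big|\sum_nc_ne^{ins-it(\beta n+\gamma n^2)}\Big|^2ds\,dt\ \geq\ c_0\sum_n|c_n|^2. \label{1d}
\end{equation}

Suppose $\gamma\neq0$. Shifting the index $n$ changes $\beta$ by a multiple of $2\gamma$, so we may assume $|\beta|\leq|\gamma|$. Since $b\not\equiv0$, there are an arc $J$ and $\tau\in(0,T]$, independent of $\beta$, such that $b(s+\beta t)$ has a uniform positive lower bound for $s\in J$ and $0\leq t\leq\tau$. Replace $s$ by $s+\beta t$ and apply (B).

Suppose $\gamma=0$. The left side of (\ref{1d}) equals
\[
\int_\T\Big|\sum_nc_ne^{ins}\Big|^2\int_0^Tb(s+\beta t)\,dt\,ds .
\]
The inner integral is $T$ times the mean of $b$ over an interval of length at least $\delta_0T$. As $\delta_0T>w$, the means over intervals of length exactly $\delta_0T$ have a positive minimum. Means over longer intervals are at least half of that minimum. This proves (\ref{1d}).\smallskip

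\emph{Step 2: finite superpositions.} Fix an integer $R\geq1$ and let $Q_R=\{0,\dots,R-1\}^3$. Let $h\nu_h\to I$, and let $v_h=\sum_{l\in Q_R}c_l\phi_l$ have norm one, where the $c_l$ may depend on $h$. We claim that
\begin{equation}
\liminf_{h\to0^+}\Obs(v_h)\geq c_0. \label{low}
\end{equation}
By Lemma \ref{LemFrame},
\[
\Obs(v_h)=\sum_{l,l'\in Q_R}c_l\overline{c_{l'}}\,\widehat{a_I}(l'-l)\int_0^Te^{-it(\lambda_{\nu_h+l}-\lambda_{\nu_h+l'})}dt+o(1).
\]
Terms with $l-l'\notin L$ vanish. If $l-l'\in L\setminus\Z k$, then $(l-l')\cdot\nabla G(I)\neq0$, so the time integral is $\mathcal O(h)$ by (\ref{taylor}).

The remaining terms split over the lines $l^*+\Z k$ with $l^*\in Q_R$. Along such a line,
\[
\lambda_{\nu_h+l^*+nk}=\lambda_{\nu_h+l^*}+\beta_hn+\gamma n^2+o(1),\qquad\beta_h=k\cdot\nabla G(\nu_h+l^*).
\]
By the definition of $\delta$, $\beta_h$ is admissible for small $h$. Up to $o(1)$, the contribution of the line is the left side of (\ref{1d}) with coefficients $c_{l^*+nk}$. Summing over the lines proves (\ref{low}).\smallskip

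\emph{Step 3: localization.} We show that (\ref{low}) holds for all unit vectors $v_h$ spanned by the $\psi_\nu$ with $|h\nu-I|\leq\varepsilon_h$, whenever $\varepsilon_h\to0$. We use the familiar device of averaging over translates of a box.

Let $\mathcal H_h$ be the span of the $\psi_\nu$ with $h\nu$ in a small fixed neighborhood of $I$. Let $A$ be the compression of $a$ to $\mathcal H_h$, and define $N_j\psi_\nu=\nu_j\psi_\nu$ for $j=0,1,2$. If $f\in C_c^\infty(\R^3)$ agrees near the well with the $j$-th action, then $N_j=f_h/h+\mathcal O(h)$ on $\mathcal H_h$, by (D). By (C), $[f_h,a]=\mathcal O(h)$. Thus $\|[N_j,A]\|\leq C$ uniformly in $h$.

For $z\in\Lambda$, let $\Pi_z$ be the projection onto the modes $\nu\in z+Q_R$. Then $R^{-3}\sum_z\Pi_z$ is the identity. With $F_R$ the Fej\'er kernel on $\T^3$, we have
\[
R^{-3}\sum_z\Pi_zA\Pi_z=\int_{\T^3}F_R(\vartheta)\,e^{i\vartheta\cdot N}Ae^{-i\vartheta\cdot N}d\vartheta,
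\]
because both sides multiply the $(\nu,\nu')$ entry of $A$ by $\prod_j(1-|\nu_j-\nu_j'|/R)_+$. This operator differs from $A$ in norm by at most $\varepsilon(R):=C\int|\vartheta|F_R(\vartheta)d\vartheta$, which tends to zero as $R\to\infty$. Since $\Pi_z$ commutes with $e^{it\Delta}$,
\[
\Obs(v_h)\geq R^{-3}\sum_z\Obs(\Pi_zv_h)-T\varepsilon(R)\geq\min_{\Pi_zv_h\neq0}\frac{\Obs(\Pi_zv_h)}{\|\Pi_zv_h\|^2}-T\varepsilon(R).
\]
Step 2 applies to a box realizing the minimum. Letting $h\to0$ and then $R\to\infty$ gives (\ref{low}), since $c_0$ does not depend on $R$.\smallskip

\emph{Step 4: conclusion.} Suppose the proposition fails. By (\ref{mass}), $\lim\|f_hu_h\|>0$ for every $f\in C_c^\infty(\R^3)$ equal to one near the well $(G(I),I_1,I_2)$. On the other hand, for a unit vector $u$,
\[
(af_hu|f_hu)=(au|f_h^*f_hu)+\mathcal O(h)\leq C(au|u)^{1/2}+\mathcal O(h),
\]
so $\Obs(f_hu_h)\to0$. Shrink the support of $f$ to the well and extract a diagonal sequence of the vectors $f_hu_h/\|f_hu_h\|$. This contradicts Step 3.
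\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmCrit}]
Suppose (\ref{crit}) holds on every torus meeting $K_a$. If a normalized sequence satisfied $\Obs(u_h)\to0$, then by (A) its measure would be a probability carried by $\R_+K_a$ for almost every $t\in(0,T)$. Proposition \ref{PropDisp} covers this set by null neighborhoods, which is a contradiction. Lemma \ref{LemHF} now gives (\ref{obs}).

Suppose (\ref{crit}) fails on a torus $\mathcal L_I$ meeting $K_a$. If $a_I\equiv0$, then $\Obs(\psi_{\nu_h})\to0$ when $h\nu_h\to I$, by Lemma \ref{LemFrame}. Otherwise $\gamma=0$ and $T\delta\leq w$. In Proposition \ref{PropConc} we can then choose $s$ so that $b(s+\beta t)=0$ for $0\leq t\leq T$, and again $\Obs(u_h)\to0$.
\end{proof}

\section{Metrics with a common geodesic flow}\label{SecS}

For the metrics (\ref{gc}),
\[
p=\rho^2+(1-\cos r)\eta_1^2+\eta_1^2+c\eta_2^2 .
\]
When $\eta_1\neq0$, the variable $r$ therefore moves as a pendulum. Let $H(\iota)\in(0,2)$ be the energy of the oscillation of $\rho^2+1-\cos r$ with action $\iota\in(0,\iota_*)$. Then
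\[
G(I)=I_1^2\big(1+H(I_0/|I_1|)\big)+cI_2^2 .
\]
Put $\mathbf K(m)=\int_0^{\pi/2}(1-m\sin^2x)^{-1/2}dx$. The period of the oscillation is $2\sqrt2\,\mathbf K(H/2)$, so $H'=\pi/(\sqrt2\,\mathbf K(H/2))$ and
\[
\kappa(\iota):=-\tfrac12H''(\iota)=\frac{\pi^2}{8\,\mathbf K(m)^3}\frac{d\mathbf K}{dm}(m),\qquad m=H(\iota)/2 .
\]
The function $\kappa$ is analytic. It tends to $1/8$ as $\iota\to0$, since $\mathbf K(m)=\frac\pi2(1+\frac m4+\cdots)$. It tends to $+\infty$ as $\iota\to\iota_*$, since $\mathbf K$ grows logarithmically as $m\to1$ while $d\mathbf K/dm\sim1/(2(1-m))$.

Let $R_\iota$ be the oscillation of action $\iota$, reparametrized to have period $2\pi$, with $R_\iota(0)=0$ and $R_\iota'(0)>0$. It is odd, it has the sign of the sine, and its amplitude $R_\iota(\pi/2)$ has positive derivative in $\iota$. Define the surfaces
\[
\Sigma_\iota=\{(r,y_1,y_2):r=R_\iota(y_2)\}.
\]
On the tori with $I_0=\iota|I_1|$ and $2c|I_2|=|I_1|H'(\iota)$, the vector $k=(1,0,-\operatorname{sign}I_2)$ is resonant. One of the two-tori $\mathcal T(I,k,s)$ projects onto $\Sigma_\iota$, and
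\begin{equation}
\gamma=c-\kappa(\iota). \label{gamma}
\end{equation}

\begin{lemma}\label{LemSigma}
If $\kappa(\iota)=c$, then $g_c$ has a stationary semiclassical measure on $S^*\T^3$ whose projection is the probability measure on $\Sigma_\iota$ that is uniform in $(y_1,y_2)$.
\end{lemma}

\begin{proof}
Take $I=(\iota,1,H'(\iota)/2c)$ and $k=(1,0,-1)$. By (\ref{gamma}) and Proposition \ref{PropConc}, applied to the dilate of $I$ with $G=1$, it suffices to prove that $\delta=0$. For $\nu=(\nu_0,m,j)\in\Lambda$ with $m>0$,
\[
k\cdot\nabla G(\nu)=mH'(\nu_0/m)-2cj .
\]
Let $\varepsilon>0$ be small. Since $\kappa$ is analytic and not constant, there is $\iota'$ with $|\iota'-\iota|<\varepsilon$ such that $d:=H''(\iota')+2c$ satisfies $0<|d|<\varepsilon$.

For large $m$, let $\nu_0$ run through $\lceil4c/|d|\rceil+2$ consecutive half-integers next to $m\iota'$. Successive values of $mH'(\nu_0/m)$ differ by $-2c+d+\mathcal O(1/m)$. Modulo $2c$, they move in one direction by steps of size between $|d|/2$ and $\varepsilon$, and they complete a full turn. One of them is therefore within $\varepsilon$ of $2cj$ for some $j\in\Z$.

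We obtain points $\nu\in\Lambda$ with $|k\cdot\nabla G(\nu)|\leq\varepsilon$ and $\nu/m\to(\iota',1,H'(\iota')/2c)$ as $m\to\infty$. A diagonal argument as $\varepsilon\to0$ gives $\delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSame}]
Choose $\iota_1<\iota_2$ with $\kappa(\iota_1)<\min F$ and $\kappa(\iota_2)>\max F$. Put
\[
\mathcal E=[\iota_1,\iota_2]\cap\kappa^{-1}(F),\qquad Z=\bigcup_{\iota\in\mathcal E}\Sigma_\iota .
\]
Then $\kappa(\mathcal E)=F$, and $Z$ is a compact subset of $\{|r|<\pi\}$. Let $a=a(r,y_2)$ be a weight whose zero set is $Z$.

We first list the geodesics contained in $Z$. Along a geodesic, $\dot y_2=2c\eta_2$ is constant. The motion of $r$ is uniform if $\eta_1=0$ and is that of a pendulum otherwise. Since $r$ stays away from $\pi$, it is either constant or an oscillation about $0$.

If $\eta_2=0$, then $y_2$ is constant, so $r$ has constant sign. Hence $r$ is constant, $\eta_1\neq0$, and $r=0$. This forces $y_2\in\{0,\pi\}$.

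If $\eta_2\neq0$, then $r$, as a function of $y_2$, has the sign of $\sin y_2$. So it is an oscillation, and $r=R_\iota(y_2)$ for some $\iota$. Comparing amplitudes at $y_2=\pi/2$ shows that $\iota\in\mathcal E$. The geodesic thus lies on one of the resonant tori described above. On such a torus $a_I\not\equiv0$, because $a(0,\pi/2)>0$.\smallskip

i) Let $c\notin F$, and suppose that a normalized sequence satisfies $\Obs(u_h)\to0$. By (\ref{gamma}), $\gamma\neq0$ on all these tori. By (A) and Proposition \ref{PropDisp}, $\mu(t)$ is carried by $\{y_2\in\{0,\pi\}\}$ for almost every $t\in(0,T)$. Now expand $u_h$ in eigenfunctions of the surface factor and apply (B) to each coefficient. This gives
\[
\int_0^T\|\mathbf 1_{(\pi/4,3\pi/4)}(y_2)\,e^{it\Delta}u_h\|^2dt\geq C^{-1}>0,
\]
a contradiction. Lemma \ref{LemHF} proves i).

ii) If $c\in F$, apply Lemma \ref{LemSigma} to some $\iota\in\mathcal E$ with $\kappa(\iota)=c$.

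iii) If $c$ is interior to $F$, this $\iota$ is interior to $\mathcal E$. The analytic function $y_2\mapsto\partial_\iota R_\iota(y_2)$ is non-zero at $\pi/2$, so it has finitely many zeros. Away from these values of $y_2$, the points of $\Sigma_\iota$ are interior to $Z$. The measure of Lemma \ref{LemSigma} therefore gives no mass to the closure of $\{a>0\}$, and the mass of the solutions in $(0,T)\times\{a>0\}$ tends to zero.

iv) The eigenvalues are $\lambda+cj^2$, where $\lambda$ is an eigenvalue of the surface factor, with eigenspace $E_\lambda$. For $c$ outside a countable set, distinct pairs $(\lambda,j^2)$ give distinct eigenvalues. The eigenspaces are then $E_\lambda\otimes\operatorname{span}\{e^{\pm ijy_2}\}$. The weight has a positive lower bound on $\{0\leq r\leq\pi,\ |y_2+\pi/2|\leq\pi/4\}$ and on $\{-\pi\leq r\leq0,\ |y_2-\pi/2|\leq\pi/4\}$. For each fixed $(r,y_1)$, apply (B) to the eigenfunction $\psi(r,y_1,\cdot)$ of the circle, and integrate in $(r,y_1)$.
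\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}, i)]
Let $N$ and $S$ be the factors of $g_c$, where $c=\kappa(\iota)$ for some $\iota$, and let $J=(\pi/4,3\pi/4)$. Choose a compact interval $X\subset(0,\pi)$ containing $R_\iota(\overline J)$ in its interior, and put $\omega=\{(r,y_1):r\notin X\}$. Every geodesic of $N$ reaches $r=0$ or stays at $r=\pi$, so it meets $\omega$. The closure of $\omega\times J$ misses $\Sigma_\iota$, and Lemma \ref{LemSigma} applies.
\end{proof}

\section{Conjugate resonant tori}\label{SecC}

In this section we prove Theorem \ref{ThmConj} for $M=\T^3$. Let $\chi\in C^\infty(\T;[0,1])$ equal one on $[0,3]$ and be supported in $(-1,4)$. Take the invariant metric given by
\[
V(r,\eta)=\chi(r)\big((r\eta_1-\eta_2)^2+\eta_1^2+\eta_2^2\big)+2(1-\chi(r))|\eta|^2 .
\]
The pair $E=49$, $\eta=(4,5)$ is a well. On its torus,
\[
\rho^2=8-(4r-5)^2,\qquad r_\pm=\frac{5\pm2\sqrt2}4\in(0,2).
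\]
Near this torus $r$ is a harmonic oscillator, so
\[
G(I)=2I_0I_1+I_1^2+I_2^2=(I_0+I_1)^2+I_2^2-I_0^2,
\]
and the torus is $\mathcal L_{I^*}$ with $I^*=(1,4,5)$.

The integral linear involution
\[
B(I_0,I_1,I_2)=(I_0,\ I_2-I_0,\ I_0+I_1)
\]
preserves $G$, fixes $I^*$, and exchanges the primitive vectors
\[
k^{(1)}=(5,-8,4),\qquad k^{(2)}=(5,-1,-3).
\]
Both are orthogonal to $\nabla G(I^*)=(8,10,10)$. For both, $\gamma=2k_0k_1+k_1^2+k_2^2=0$.

Let $\mathcal T_j=\mathcal T(I^*,k^{(j)},0)$. On a small $B$-invariant cone about $I^*$, define
\[
\Phi(I,\theta)=(BI,B^{\top}\theta).
\]
This is a homogeneous symplectic involution that preserves $p$ and exchanges $\mathcal T_1$ and $\mathcal T_2$. Extend it to the opposite cone in $T^*M$ by requiring that it commute with $(x,\xi)\mapsto(x,-\xi)$.

Put $\zeta_1=-2y_1+y_2$ and $\zeta_2=y_1+3y_2$. The torus $\mathcal T_j$ is invariant under the circle of translations of $y$ that preserve $\zeta_j$. Its projection $Z_j\subset\T^3$ is therefore the preimage of a closed curve in the variables $(r,\zeta_j)$. Let $a_j=a_j(r,\zeta_j)$ be a weight with zero set $Z_j$. Part i) of the theorem follows from the next lemma.

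\begin{lemma}\label{LemK}
Up to dilation and reversal, every geodesic contained in $Z_j$ lifts to $\mathcal T_j$.
\end{lemma}

\begin{proof}
For $r\in[0,3]$, Hamilton's equations give
\[
\dot r=2\rho,\quad\dot\rho=-2\eta_1(r\eta_1-\eta_2),\quad\dot y_1=2r(r\eta_1-\eta_2)+2\eta_1,\quad\dot y_2=4\eta_2-2r\eta_1 .
\]
On $\mathcal L_{I^*}$ this yields $\dot\zeta_j=2q_j(r)$, where
\[
q_1(r)=-2(4r+1)(r-1),\qquad q_2(r)=4r^2-17r+34 .
\]
Neither polynomial vanishes at $r_\pm$. On $\mathcal T_j$, the pair $(r,\rho)$ determines $\zeta_j$ up to finitely many values. So the curve has finitely many points over each $r$, and over $(r_-,r_+)$ it is a finite union of smooth graphs of slope $d\zeta_j/dr=q_j(r)/\rho$.

Consider a geodesic in $Z_j$, with energy $\tilde E$ and momenta $\tilde\eta$. Suppose first that $r$ is constant. Then $\zeta_j$ is constant too, and $\tilde\eta_1(r\tilde\eta_1-\tilde\eta_2)=0$. Thus $\dot y$ is a non-zero multiple of $(1,r)$ or of $(-r,2)$. It follows that $\dot\zeta_1$ is a non-zero multiple of $r-2$ or $2r+2$, and $\dot\zeta_2$ is a non-zero multiple of $1+3r$ or $6-r$. None of these vanishes on $(0,2)$, so this case does not occur.

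Hence $r$ is not constant, and on some open interval the geodesic follows one of the graphs. Its own slope is $\tilde q(r)/\tilde\rho$ for a polynomial $\tilde q$. Squaring, we get the identity of rational functions
\[
\frac{\tilde q(r)^2}{\tilde E-|\tilde\eta|^2-(r\tilde\eta_1-\tilde\eta_2)^2}=\frac{q_j(r)^2}{8-(4r-5)^2}.
\]
The right side has poles at $r_\pm$, so the two denominators are proportional. After dilation and reversal, $\tilde\eta=(4,5)$ and $\tilde E=49$.

At a point where $q_j\neq0$, equality of the slopes now gives $\tilde\rho=\rho$. There the geodesic has the same $(r,\zeta_j,\rho,\eta)$ as a point of $\mathcal T_j$. By translation invariance it belongs to $\mathcal T_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmConj}, ii) on $\T^3$]
By Lemma \ref{LemK}, Theorem \ref{ThmCrit} applies to $a_j$. The only tori to examine are a dilate of $\mathcal L_{I^*}$ and its reverse. They have the same $\gamma$, $\delta$ and $w$, since $G$ and $\Lambda$ are even in $\eta$. The function $b$ vanishes only at $s=0$. So for both weights $a_I\not\equiv0$, $w=0$ and $\gamma=0$, and everything depends on $\delta$. We compute
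\[
k^{(1)}\cdot\nabla G(\nu)=-16\nu_0-6\nu_1+8\nu_2,\qquad k^{(2)}\cdot\nabla G(\nu)=-2\nu_0+8\nu_1-6\nu_2 .
\]
The first expression vanishes at the points $(n+\frac12,4n,5n+1)\in\Lambda$, which tend to infinity in the direction of $I^*$. So $\delta=0$ for $a_1$, and (\ref{crit}) fails for every $T$. Proposition \ref{PropConc} gives a stationary measure on $K_{a_1}$.

The second expression is an odd integer at every point of $\Lambda$. So $\delta\geq1$ for $a_2$, and (\ref{crit}) holds for every $T>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}, ii)]
Pull back the metric and $a_2$ by $(r,y_1,y_2)\mapsto(r,y_1,2y_2)$. The new metric is invariant, with Hamiltonian $\tilde G(I)=G(I_0,I_1,I_2/2)$. The preimage of $\mathcal T_2$ is $\mathcal T(\tilde I,\tilde k,0)$, where $\tilde I=(1,4,10)$ and $\tilde k=(5,-1,-6)$. We still have $\gamma=0$. But now
\[
\tilde k\cdot\nabla\tilde G(\nu)=-2\nu_0+8\nu_1-3\nu_2
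\]
vanishes at $(n+\frac32,4n,10n-1)$. So $\delta=0$, and Proposition \ref{PropConc} applies.
\end{proof}

\section{Other manifolds}\label{SecO}

The symmetry of the metric is needed only near the tori under study.

\begin{lemma}\label{LemLoc}
Let $\T^3$ carry an invariant metric and a symmetric weight. Let $O=J\times\T^2$, where $J$ is an open arc, and suppose $\mathcal L_I\subset T^*O$. Let $M'$ be a Riemannian three-manifold with a weight, containing an isometric copy of $O$ on which the two weights agree. Then Propositions \ref{PropConc} and \ref{PropDisp} hold for $\mathcal L_I$ in $M'$.
\end{lemma}

\begin{proof}
Let $\Delta'$ be the Laplacian of $M'$, and let $\chi\in C_c^\infty(O)$ equal one near the projection of $\mathcal L_I$. If $f$ is supported close enough to the well, (C) shows that $f_h[\Delta,\chi]$, $[\Delta,\chi]f_h$ and $(1-\chi)f_h$ are $\mathcal O(h^\infty)$ on $L^2$. By Duhamel's formula, locally uniformly in $t$,
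\[
f_h\chi e^{it\Delta'}=e^{it\Delta}f_h\chi+\mathcal O(h^\infty),\qquad e^{it\Delta'}\chi f_h=\chi f_he^{it\Delta}+\mathcal O(h^\infty).
\]

Let $(u_h)$ be a normalized sequence on $M'$. By the first identity, $f_h\chi u_h$ satisfies (\ref{mass}), and $\Obs(f_h\chi u_h)\to0$ on $\T^3$ whenever $\Obs(u_h)\to0$ on $M'$. Step 4 of the proof of Proposition \ref{PropDisp} therefore applies with $f_h\chi u_h$ in place of $f_hu_h$.

The sequences of Proposition \ref{PropConc} can be chosen to satisfy $u_h=f_hu_h$, where $f=1$ near the well. By the second identity, $\chi u_h$ has the same semiclassical measure on $M'$. A spectral cut-off and a renormalization change $\chi u_h$ by $o(1)$ and make the sequence normalized.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{ThmConj}]
Embed $[0,3]\times\T^2$ in a coordinate chart of $M$. Extend the metric and weights of Section \ref{SecC} from $O=(1/4,5/2)\times\T^2$ to $M$, keeping the weights positive outside $O$. The sets $K_{a_j}$ and the map $\Phi$ are unchanged. By Lemma \ref{LemLoc}, the proof of Theorem \ref{ThmCrit} applies on $M$, and the computation of $\delta$ gives ii).
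\end{proof}

\begin{remark}
Parts i)--iii) of Theorem \ref{ThmSame} hold, with smooth metrics, on $N\times\T$ for every surface $N$. Give an annulus of $N$ the metric $dr^2+(2-\cos r)^{-1}dy_1^2$, with $r$ in an interval large enough to contain the projection of $Z$, and use Lemma \ref{LemLoc}. They also hold after taking the product with any further manifold $X$ and pulling back the weight. Indeed, an expansion in eigenfunctions of $X$ shows that this does not affect (\ref{obs}). So the geodesic flow fails to determine observability in every dimension $d\geq3$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AFM} N. Anantharaman, C. Fermanian-Kammerer, F. Maci\`a. Semiclassical completely integrable systems: long-time dynamics and observability via two-microlocal Wigner measures. \emph{Amer. J. Math.} 137 (2015), 577--638.
\bibitem{ALM} N. Anantharaman, M. L\'eautaud, F. Maci\`a. Wigner measures and observability for the Schr\"odinger equation on the disk. \emph{Invent. Math.} 206 (2016), 485--599.
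\bibitem{AM} N. Anantharaman, F. Maci\`a. Semiclassical measures for the Schr\"odinger equation on the torus. \emph{J. Eur. Math. Soc.} 16 (2014), 1253--1288.
\bibitem{AR} N. Anantharaman, G. Rivi\`ere. Dispersion and controllability for the Schr\"odinger equation on negatively curved manifolds. \emph{Anal. PDE} 5 (2012), 313--338.
\bibitem{BLR} C. Bardos, G. Lebeau, J. Rauch. Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary. \emph{SIAM J. Control Optim.} 30 (1992), 1024--1065.
\bibitem{BG} N. Burq, P. G\'erard. Condition n\'ecessaire et suffisante pour la contr\^olabilit\'e exacte des ondes. \emph{C. R. Acad. Sci. Paris} 325 (1997), 749--752.
\bibitem{BS} N. Burq, C. Sun. Time optimal observability for Grushin Schr\"odinger equation. \emph{Anal. PDE} 15 (2022), 1487--1530.
\bibitem{BZ} N. Burq, M. Zworski. Geometric control in the presence of a black box. \emph{J. Amer. Math. Soc.} 17 (2004), 443--471.
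\bibitem{Ch} A.-M. Charbonnel. Comportement semi-classique du spectre conjoint d'op\'erateurs pseudodiff\'erentiels qui commutent. \emph{Asymptotic Anal.} 1 (1988), 227--261.
\bibitem{CdV} Y. Colin de Verdi\`ere. Bohr--Sommerfeld rules to all orders. \emph{Ann. Henri Poincar\'e} 6 (2005), 925--936.
\bibitem{DS} M. Dimassi, J. Sj\"ostrand. \emph{Spectral asymptotics in the semi-classical limit}. Cambridge University Press, 1999.
\bibitem{DJN} S. Dyatlov, L. Jin, S. Nonnenmacher. Control of eigenfunctions on surfaces of variable curvature. \emph{J. Amer. Math. Soc.} 35 (2022), 361--465.
\bibitem{Ha} A. Haraux. S\'eries lacunaires et contr\^ole semi-interne des vibrations d'une plaque rectangulaire. \emph{J. Math. Pures Appl.} 68 (1989), 457--465.
\bibitem{HR} B. Helffer, D. Robert. Puits de potentiel g\'en\'eralis\'es et asymptotique semi-classique. \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 41 (1984), 291--331.
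\bibitem{Ja} S. Jaffard. Contr\^ole interne exact des vibrations d'une plaque rectangulaire. \emph{Portugal. Math.} 47 (1990), 423--429.
\bibitem{La} C. Laurent. Internal control of the Schr\"odinger equation. \emph{Math. Control Relat. Fields} 4 (2014), 161--186.
\bibitem{Le} G. Lebeau. Contr\^ole de l'\'equation de Schr\"odinger. \emph{J. Math. Pures Appl.} 71 (1992), 267--291.
\bibitem{M09} F. Maci\`a. Semiclassical measures and the Schr\"odinger flow on Riemannian manifolds. \emph{Nonlinearity} 22 (2009), 1003--1020.
\bibitem{M10} F. Maci\`a. High-frequency propagation for the Schr\"odinger equation on the torus. \emph{J. Funct. Anal.} 258 (2010), 933--955.
\bibitem{M11} F. Maci\`a. The Schr\"odinger flow in a compact manifold: high-frequency dynamics and dispersion. In \emph{Modern aspects of the theory of partial differential equations}, Birkh\"auser, 2011.
\bibitem{MR} F. Maci\`a, G. Rivi\`ere. Concentration and non-concentration for the Schr\"odinger evolution on Zoll manifolds. \emph{Comm. Math. Phys.} 345 (2016), 1019--1054.
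\bibitem{Wu} J. Wunsch. Non-concentration of quasimodes for integrable systems. \emph{Comm. Partial Differential Equations} 37 (2012), 1430--1444.
\bibitem{Zw} M. Zworski. \emph{Semiclassical analysis}. American Mathematical Society, 2012.
\end{thebibliography}

\end{document}
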